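\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\renewcommand\setminus{\smallsetminus}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\res}{{\restriction}}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\SRM}{SRM}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{cory}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}

\title[Spectra with one ternary relation]{Every spectrum is a spectrum of a flat strongly minimal theory in a language with one ternary relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Spectrum of recursive models, Strongly minimal theory, Flatness, Hrushovski construction}
\subjclass[2020]{03C57, 03D45, 03C30}

\begin{document}

\begin{abstract}
We show that every spectrum of recursive models of an uncountably categorical theory is the spectrum of a flat, non-disintegrated, strongly minimal theory of a single ternary relation. These spectra are exactly the $\emptyset^{(\omega+1)}$-limitwise monotonic subsets of $\omega+1$. In contrast, the spectra of model complete strongly minimal theories which are not locally modular are exactly the sets which meet $\omega$ in an initial segment.
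\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a complete theory in a recursive language which is uncountably categorical and not countably categorical. Baldwin and Lachlan \cite{BL} showed that its countable models can be listed by dimension as $M_0\prec M_1\prec\cdots\prec M_\omega$. We write $\SRM(T)$ for the set of $k\leq\omega$ such that $M_k$ has a recursive copy, and we call the sets of this form \emph{spectra}. The spectrum problem is to describe them.

The published examples are all finite or cofinite. The main ones are these.

\begin{thm}
Besides $\emptyset$ and $\omega+1$, each of these sets is the spectrum of a strongly minimal theory:
\begin{itemize}
\item $\{0\}$ (Goncharov \cite{Go78}) and $[0,n]$ (Kudaibergenov \cite{Ku80});
\item $[0,\omega)$ and $[1,\omega]$ (Khoussainov, Nies and Shore \cite{KNS97});
\item $[1,\alpha)$ for $2\leq\alpha\leq\omega$ (Nies, and Hirschfeldt and Nies; see \cite{Ni99});
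\item $\{\omega\}$ (Hirschfeldt, Khoussainov and Semukhin \cite{HKS06});
\item $\{0,\omega\}$ (Andrews \cite{A0w});
\item $[0,n]\cup\{\omega\}$ (Andrews and Mermelstein \cite{AM1}).
\end{itemize}
\end{thm}

In the other direction, Nies \cite{Ni99} observed that spectra are $\Sigma^0_3$ in $\emptyset^{(\omega)}$. Much of the later work tries to narrow this gap by assuming that $T$ is strongly minimal, that its signature is finite, and that its geometry is of a given kind. For the classical geometries these assumptions are very strong.

\begin{thm}[Andrews--Medvedev \cite{AMed}]
A strongly minimal theory in a finite signature which is disintegrated, or is a modular expansion of a group, has spectrum $\emptyset$, $\{0\}$ or $\omega+1$.
\end{thm}

Herwig, Lempp and Ziegler \cite{HLZ} had realized $\{0\}$ in a finite signature. Further examples in finite signatures \cite{A0n,AM1} come from Hrushovski's construction \cite{Hr93}, and so have the following geometric property.

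\begin{defn}
A strongly minimal theory is flat if $\sum_{s\subseteq I}(-1)^{|s|}\dim(E_s)\leq 0$ for each finite family $(E_i)_{i\in I}$ of closed sets of finite dimension. Here $E_s=\bigcap_{i\in s}E_i$ for $s\neq\emptyset$, and $E_\emptyset=\bigcup_{i\in I}E_i$.
\end{defn}

In each of these examples, $\SRM(T)\cap\omega$ is an initial segment of $\omega$. We show that, nevertheless, strong minimality, flatness and a finite signature together place no restriction at all on the spectrum.

\begin{defn}
A set $S\subseteq\omega+1$ is $Z$-limitwise monotonic if it is empty or equals $\{\sup_s f(e,s)\mid e\in\omega\}$ for some $Z$-recursive $f\colon\omega^2\to\omega$.
\end{defn}

\begin{thm}\label{main}
For $S\subseteq\omega+1$, the following are equivalent.
\begin{enumerate}
\item $S$ is the spectrum of a flat, non-disintegrated, strongly minimal theory whose signature is one symmetric ternary relation.
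\item $S$ is the spectrum of an uncountably categorical theory.
\item $S$ is $\emptyset^{(\omega+1)}$-limitwise monotonic.
\end{enumerate}
\end{thm}

The content of the theorem is the construction of the theory in (1). It applies to $\{2\}$, to the even numbers, and to every arithmetical set. It also applies to every set which contains $\omega$ and satisfies Nies's bound, since a value whose $\Sigma^0_2(\emptyset^{(\omega+1)})$ witness fails can be sent to infinity.

The theory in \cite{AM1} has one more property, model completeness, and this one does restrict the spectrum. Andrews and Mermelstein \cite{AM2} proved that the spectrum of a model complete, flat, non-disintegrated theory either meets $\omega$ in an initial segment or is one of $\{1\}$, $\{2\}$, $\{0,2\}$, $\{1,2\}$. They left these four sets open. We exclude all four, and we do not need flatness.

\begin{thm}\label{mc}
A set $S\subseteq\omega+1$ is the spectrum of a model complete strongly minimal theory which is not locally modular if and only if $S\cap\omega$ is an initial segment of $\omega$.
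\end{thm}

Several ingredients of Theorem \ref{main} come from earlier work. Coding a relation by the number of extensions over a tuple is due to Andrews \cite{A0n,A0w}, who also used such codings to reach unbounded quantifier complexity \cite{A13}. Unblockable extensions come from \cite{AM1}, as does the idea of defeating a basis with a relation which disappears in the limit. Our guesses at iterated jumps are a form of the method of true stages \cite{Mo14}, which descends from the Ash--Knight systems \cite{AK}.

The new point is how to combine these. Once a theory has relations of high quantifier complexity, an opposing model can use them to make an element algebraic without being seen by the strategy which is attacking it. We arrange that each quantifier level watches the next one, and threatens to make the relations of the next level visible. A model which cheats at any level is then caught at the level below, and so eventually by the original strategy.

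\section{Background}

\subsection{Notation}

In our constructions a symbol of arity $n\geq1$ is interpreted as a set of $n$-element sets. An \emph{edge} is a symbol together with a set on which it holds, so one set may carry several edges. For finite $Y$, let $\delta_\Gamma(Y)$ be $|Y|$ minus the number of edges in $Y$ with symbol in $\Gamma$. We omit $\Gamma$ when it is the whole language. We write $A\leq B$, and say that $A$ is \emph{strong} in $B$, if $A\subseteq B$ and each finite $Y\subseteq B$ contains at most $|Y\setminus A|$ edges which are not inside $A$. This relation is transitive.

For a binary string $\sigma$, let $\sigma'$ be the set of $x<|\sigma|$ such that $\Phi^\sigma_x(x)$ converges in $|\sigma|$ steps. We identify sets with their characteristic functions and write $\preceq$ for initial segments.

\subsection{Hrushovski constructions where $\mu$ depends on a condition}

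We need a variant of the constructions in \cite{Hr93,AM1}, and we include the proofs. Fix a countable language $\L$ containing a ternary symbol $R$. Patterns, defined next, are the minimally simply algebraic extensions with the edges of the base forgotten.

\begin{defn}
A \emph{pattern} $\gamma$ is a finite structure partitioned into sets $F$ and $C\neq\emptyset$ such that there are exactly $|C|$ edges, no edge is inside $F$, each point of $F$ is on an edge, and $F\cup C'$ contains fewer than $|C'|$ edges whenever $\emptyset\neq C'\subsetneq C$.

A \emph{site} in $M$ is a pair $(\gamma,f)$ with $f\colon F\to M$ injective. Its \emph{base} is $f(F)$. A \emph{realization} is the image of $C$ under an injection $F\cup C\to M$ which extends $f$ and preserves edges (but not necessarily non-edges). We write $M\oplus_f\gamma$ for $M$ together with a new realization and no other new edges.
\end{defn}

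Note that $M\leq M\oplus_f\gamma$, and that disjoint realizations use different edges.

\begin{lem}\label{count}
Let $A\leq B$, and let $C_1,\dots,C_r$ be disjoint realizations of a site in $B$ with base $X$.
\begin{enumerate}[(a)]
\item If $X\subseteq A$, then each $C_j$ is contained in $A$ or disjoint from $A$.
\item If $r>|X|$ and $X\cup\bigcup_jC_j\not\subseteq A$, then some $C_j$ is disjoint from $A$.
\end{enumerate}
\end{lem}
\begin{proof}
Call $C_j$ split if it meets $A$ and $X\cup C_j\not\subseteq A$. By the definition of a pattern, fewer than $|C_j\cap A|$ of the edges of a split $C_j$ are inside $A$. So more than $|C_j\setminus A|$ of them are not. Apply $A\leq B$ to the union of $X$ and the split realizations. This shows that at most $|X\setminus A|$ realizations are split, which gives both claims.
\end{proof}

\begin{defn}
A \emph{condition} on $n$-element sets $X$ is ``true'', or $U(X)$ or $\neg U(X)$ for a symbol $U$, or a finite disjunction of statements
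\[
\exists Y\supseteq X\ \bigl(|Y|\leq\ell\wedge\delta_\Gamma(Y)<k\bigr)
\]
with $\Gamma$ finite. A \emph{specification} assigns conditions $\phi_\gamma$ to some isomorphism types of patterns. For a site $(\gamma,f)$ in $M$ with base $X$, let
\[
\mu_M(\gamma,f)=\begin{cases}|X|+2&\text{if $\phi_\gamma$ is defined and $M\models\neg\phi_\gamma(X)$,}\\ |X|+3&\text{otherwise.}\end{cases}
\]
We call $M$ \emph{legal} if no site has more than $\mu_M(\gamma,f)$ disjoint realizations.
\end{defn}

Conditions are existential. They are also absolute between $A$ and $B$ when $X\subseteq A\leq B$, since a witness $Y$ can be replaced by $Y\cap A$. In particular, strong subsets of legal structures are legal. Fix a specification.

\begin{lem}\label{violation}
Suppose $M$ is legal and $M\oplus_f\gamma=M\cup C$ exceeds the bound at a site $(\gamma',f')$ with base $X'$. Then this site has a realization inside $C$. Hence $X'\subseteq f(F)\cup C$, and there are only finitely many possibilities for $(\gamma',f')$ up to isomorphism. If $X'\subseteq M$, then $(\gamma,f)$ already has $\mu_M(\gamma,f)$ disjoint realizations in $M$.
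\end{lem}
\begin{proof}
Take a family of disjoint realizations exceeding the bound. By absoluteness, the family and $X'$ are not both contained in $M$. By Lemma \ref{count}(b), some member $C'$ lies in $C$, and so all of its edges are new. If $X'\subseteq M$, then $f(F)\cup C'$ contains $|C'|$ new edges. Thus $C'=C$, the two sites are isomorphic, and the other members of the family lie in $M$.
\end{proof}

\subsection{The theory of a specification}

Let $\hat T$ express the following properties of $M$.
\begin{enumerate}[(T1)]
\item $\delta(Y)\geq0$ for all finite $Y\subseteq M$.
\item $M$ is legal.
\item For no site $(\gamma,f)$ is $M\oplus_f\gamma$ legal.
\end{enumerate}
The first two are elementary. Given these, so is the third: $M\oplus_f\gamma$ is interpretable in $M$ uniformly in $f$, and by Lemma \ref{violation} only finitely many bounds have to be checked. The next lemma is the unblockability criterion of \cite{AM1}.

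\begin{lem}\label{unblock}
If each point of $C$ is on at most three edges of $\gamma$, then each site $(\gamma,f)$ in a model $M$ of $\hat T$ has $\mu_M(\gamma,f)$ disjoint realizations.
\end{lem}
\begin{proof}
A site in $M\oplus_f\gamma$ whose base contains a new point has at most three disjoint realizations. So the violation given by (T3) has its base in $M$, and Lemma \ref{violation} applies.
\end{proof}

\begin{thm}\label{sm}
$\hat T$ is complete, strongly minimal, flat and non-disintegrated. In its models $\acl(\emptyset)$ is infinite, and the dimension of a finite set $X$ is
\[
d(X)=\min\{\delta(Y)\mid Y\supseteq X\text{ finite}\}.
\]
\end{thm}
\begin{proof}
To get a model, start with $\emptyset$, consider each site infinitely often, and add a realization whenever the result is legal. The chain is strong, so by absoluteness its union satisfies $\hat T$. For $r\geq4$, the consecutive triples in a cycle of length $r$ form an $R$-pattern with empty base. By Lemma \ref{unblock}, every model therefore has arbitrarily large finite sets with $\delta=0$.

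Let $M\models\hat T$, let $A\leq M$ be finite, and let $B=A\oplus_f\gamma=A\cup C$ be legal. We claim that $B$ embeds strongly in $M$ over $A$. We have $B\leq M\oplus_f\gamma$, and the latter exceeds the bound at some site with base $X'\subseteq B$. If $X'$ met $C$, every realization of that site would meet $B$, and so lie in $B$ by Lemma \ref{count}(a). This contradicts the legality of $B$. So by Lemma \ref{violation}, $(\gamma,f)$ has $\mu_M(\gamma,f)=\mu_B(\gamma,f)$ disjoint realizations in $M$. As $B$ is legal, one of them, $C'$, is not contained in $A$, and so is disjoint from $A$. Since $A\leq M$, the set $A\cup C'$ has no further edges and is strong in $M$. This proves the claim.

For finite $X$, submodularity of $\delta$ gives a least $\overline X\supseteq X$ with $\delta(\overline X)=d(X)$. It is strong, it is unchanged in elementary extensions, and hence it is algebraic over $X$. Every finite strong extension is a tower of steps, each of which adds an isolated point or a realization of a pattern. If $d(Xx)=d(X)$, then $x$ lies in a tower of steps of the second kind over $\overline X$, all strong in $M$. Over a strong set $A$, a realization $C'$ outside $A$ has $A\cup C'\leq M$. So by Lemma \ref{count}(a) such realizations are equal or disjoint, and there are finitely many of them. Thus $x\in\acl(X)$. If instead $d(Xx)>d(X)$, then $\overline X\cup\{x\}$ is strong and $x$ is isolated in it. Such $x$ exist in every $\aleph_0$-saturated model.

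It follows that the isomorphisms between finite strong subsets of $\aleph_0$-saturated models form a back-and-forth system. So $\hat T$ is complete, and the elements $x$ with $d(Xx)>d(X)$ realize the unique non-algebraic type over $X$. Hence $\hat T$ is strongly minimal with dimension function $d$. The geometry given by $d$ on any hypergraph is flat, by the proof of \cite[Lemma 15]{Hr93}. Finally, the claim extends an independent pair to a strong triple carrying one edge, so the geometry is not disintegrated.
\end{proof}

Since $\acl(\emptyset)$ is infinite, the $k$th model of $\hat T$ is the model of dimension $k$.

\begin{defn}
Let $G$ be a ternary symbol, $n\geq1$ and $r\geq\max(n,3)$. The \emph{code} of arity $n$ and length $r$ \emph{carried by} $G$ is the pattern with $F=\{a_0,\dots,a_{n-1}\}$, $C=\{c_0,\dots,c_{r-1}\}$, and $G$-edges $\{c_j,c_{j+1\bmod r},a_{j\bmod n}\}$ for $j<r$.

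For a code $q$, let $q[X]$ be the existential $\{G\}$-formula saying that $q$ has $n+3$ disjoint realizations over some enumeration of $X$.
\end{defn}

\begin{cory}\label{coding}
If the specification assigns $\phi$ to a code $q$, then $\hat T\models q[X]\leftrightarrow\phi(X)$.
\end{cory}
\begin{proof}
Each $c_j$ is on two edges, so Lemma \ref{unblock} applies.
\end{proof}

\section{Constructing $T$}

Let $K=\emptyset^{(\omega+1)}$, and fix a non-empty $K$-limitwise monotonic set $S=\{d_e\mid e\in\omega\}$, with $d_e=\sup_sf(e,s)$. Let $g(e,\tau)$ be the largest value $f(e,s)\leq|\tau|$, with $s<|\tau|$, which is computed from the oracle string $\tau$ in $|\tau|$ steps, or $0$ if there is none. Then $g$ is recursive and monotone in $\tau$, and $d_e=\lim_jg(e,K\res j)$.

We will produce a specification in an infinite language $\hat\L$, all of whose symbols are definable from $R$ by iterating Corollary \ref{coding}. The theory $T$ will be the reduct to $\{R\}$.

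Here is the idea for showing that $\bar b$ is not a basis of a recursive model $B$. We offer a relation $P$ and wait for $c$ with $P(\bar bc)$. We then keep replacing the code for $P$, dropping an old code only after $B$ has shown the next one on $\bar bc$. If this goes on forever, $P$ is not in $\hat\L$. If it stops, $P$ is in $\hat\L$, and any second reason for $c$ to be algebraic over $\bar b$ makes $\bar b$ dependent. To expose such reasons, we issue codes for dependence at every higher quantifier level. Before a level lets the next one proceed, $B$ must refute the apparent witnesses for these codes on $\bar bc$. While it waits, these codes are made equivalent to a code one level lower.

The next four subsections describe a single recursive construction.

\subsection{The path at stage $t$}

Stage $t$ visits a finite sequence of \emph{nodes}. It starts at the root $0$ and ends by creating a new node, which we name $t$. Each visited node $\nu$ has a \emph{history} $H_t(\nu)$, which is a set of stages with minimum $\nu$ and maximum $t$, and a \emph{guess} $\sigma_t(\nu)\in2^{<\omega}$. Each visited node other than $t$ has an \emph{outcome}, either $\infty$ or a \emph{wait} $(s,\alpha)$.

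The \emph{level} of a node is the number of outcomes $\infty$ before it on the path. A node $\nu$ of level $m$ is guessing at $\emptyset^{(m)}$. At the end of a stage at which it is created or has outcome $\infty$, it poses finitely many \emph{questions}, each about a different node $\alpha$. A question is a $\Sigma^0_{m+1}$ sentence, put in the form $x\in\emptyset^{(m+1)}$. It is \emph{answered} at stage $t$ if $x\in\sigma_t(\nu)'$.

Let $H_t(0)=[0,t]$ and $\sigma_t(0)=0^t$. Suppose we have reached a node $\lambda<t$. Let $s$ be the last stage in $H_t(\lambda)\setminus\{t\}$ at which $\lambda$ was created or had outcome $\infty$.
\begin{itemize}
\item Suppose some question which $\lambda$ posed at $s$ is unanswered. Let $\alpha$ be least such that the question about $\alpha$ is unanswered. The outcome is $(s,\alpha)$. The next history consists of the stages in $H_t(\lambda)$ at which $\lambda$ has this outcome, and the next guess is $\sigma_t(\lambda)$.
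\item Otherwise the outcome is $\infty$. If $s=\lambda$, let $H=\emptyset$. If not, let $\nu$ be the node which followed $\lambda$ at stage $s$, and let $H=\{u\in H_s(\nu)\mid\sigma_u(\nu)\preceq\sigma_t(\lambda)'\}$. The next history is $H\cup\{t\}$, and the next guess is $\sigma_t(\lambda)'\res|H|$.
\end{itemize}
The next node is the minimum of the next history. In the second case the guesses along $H_s(\nu)$ are nested and have lengths $0,1,2,\dots$, so $H$ is a non-empty initial segment of $H_s(\nu)$. Histories strictly shrink along the path, so the path ends at $t$. Induction on $t$ gives the following.

\begin{obs}\label{coherent}
If $u\in H_t(\nu)$, then stages $u$ and $t$ reach $\nu$ through the same nodes and outcomes, $H_u(\nu)=H_t(\nu)\cap[0,u]$, and $\sigma_u(\nu)\preceq\sigma_t(\nu)$. If $\nu$ follows a wait of $\lambda$, then $H_t(\nu)$ is a final segment of $H_t(\lambda)$.
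\end{obs}

The last assertion holds because answers persist along a history. By the first, the nodes form a tree, and we can speak of the path to a node.

\subsection{Tasks and lists}

Let $B_i$ be the $i$th partial recursive $\{R\}$-structure on $\omega$. For each $i$ and each finite $\bar b\subseteq\omega$ there is a \emph{pin task} $(i,\bar b)$, whose \emph{rank} is the number coding this pair. If $\bar b\neq\emptyset$ there is also a \emph{trap task} $(i,\bar b)$, whose rank is $i$. The first aims to keep $\bar b$ from being a basis of $B_i$, and the second aims to make it dependent. A string $\tau$ \emph{permits} a pin task if $g(e,\tau)\neq|\bar b|$ for all $e$ up to and including its rank. It permits a trap task if $g(e,\tau)<|\bar b|$ for all such $e$. Fix a recursive enumeration of the tasks in which each occurs infinitely often.

When a node $\nu$ is created, it receives a string $\tau_\nu$, which is a guess at $K$, and a \emph{list} $\alpha_0<\dots<\alpha_{r-1}$ of nodes on the path to $\nu$. We will have $|\tau_{\alpha_j}|=j$ and $\tau_{\alpha_j}\preceq\tau_\nu$. For the root, the string and the list are empty. Let $t>0$ have parent $\lambda$.

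If $t$ follows a wait $(s,\alpha)$, then $\alpha$ will be on the list of $\lambda$. The list of $t$ is the part of that list strictly before $\alpha$, and $\tau_t=\tau_\alpha$.

Suppose $t$ follows the outcome $\infty$. The guesses along the path at stage $t$ form a finite partial approximation to $\emptyset^{(\omega)}=\bigoplus_m\emptyset^{(m)}$. Let $K_t$ be the set of $x<t$ such that $\Phi_x(x)$ converges in $t$ steps from this partial oracle. Keep those $\alpha$ on the list of $\lambda$ with $\tau_\alpha\preceq K_t$, and let $j$ be their number. Append $t$ to form the list of $t$, and let $\tau_t=K_t\res j$. If the $j$th task is permitted by $\tau_t$ and is not retired, assign it to $t$, and call $t$ a \emph{pin} or a \emph{trap} accordingly. Here a task is \emph{retired} if the path to $t$ contains
\begin{itemize}
\item a wait $(s,\alpha)$ such that $\alpha$ was assigned this task, or
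\item in the case of a trap task, the outcome $\infty$ of a trap of the same rank.
\end{itemize}

We say that $\lambda$ \emph{watches} $\alpha$ if $\alpha$ is a pin on the list of $\lambda$, or $\alpha=\lambda$ is a trap. Note that along a path, a node which leaves the list never returns. Also, if $\alpha$ is on the list of a later node, then $\alpha$ has outcome $\infty$ on the path to that node.

\subsection{Symbols and codes}

Let $\ell(t)=(t+1)^2$. Each node $\nu$ \emph{owns} the following new symbols: a ternary symbol $G_\nu$; $2\ell(\nu)$ \emph{spare} symbols of each arity from $1$ to $\ell(\nu)$; and, if $\nu$ is a pin with task $(i,\bar b)$, a symbol $P_\nu$ of arity $|\bar b|+1$.

The finite language $\L_\nu$ consists of $R$, the spare symbols of $\nu$ and of the nodes before it, the symbols $G_\lambda$ for $\lambda$ strictly before $\nu$, and the symbols $P_\lambda$ for those pins $\lambda$ which wait on the path to $\nu$. Let $R_\nu=G_\lambda$, where $\lambda$ is the last node with outcome $\infty$ on the path to $\nu$. If there is no such node, let $R_\nu=R$.

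Let $\alpha$ have task $(i,\bar b)$. Put $n_\alpha=|\bar b|+1$ if $\alpha$ is a pin and $n_\alpha=|\bar b|$ if it is a trap. For sets $X$ of size $n_\alpha$, let $D_{\nu,\alpha}(X)$ be the condition
\[
\exists Y\supseteq X\ \Bigl(|Y|\leq\ell(\nu)\wedge\bigl(\delta_{\L_\nu\setminus\{P_\alpha\}}(Y)<|X|\ \vee\ \delta_{\L_\nu}(Y)<|X|-1\bigr)\Bigr).
\]
Unless $\alpha$ is a pin which waits on the path to $\nu$, this just asks for $\delta_{\L_\nu}(Y)<|X|$.

A node $\nu$ \emph{issues} codes, all carried by $R_\nu$. A code issued at stage $t$ has a previously unused length greater than $\ell(t)$. When $\nu$ is created, it issues these \emph{standing codes}:
\begin{itemize}
\item a code with condition $\neg G_\nu(X)$, and for each spare symbol $J$ of $\nu$ a code with condition $J(X)$;
\item an \emph{$\alpha$-code} with condition $D_{\nu,\alpha}$, for each pin $\alpha\neq\nu$ such that $\alpha$ is on the list of $\nu$ or $\nu$ immediately follows a wait $(s,\alpha)$;
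\item an \emph{$\alpha$-code} of arity $n_\alpha$ with condition ``true'', if $\nu$ immediately follows the outcome $\infty$ of a trap $\alpha$.
\end{itemize}
In addition, a pin $\nu$ issues a \emph{pin code} with condition $P_\nu(X)$ when it is created and whenever it has outcome $\infty$.

The following codes are \emph{active} at stage $t$.
\begin{enumerate}[({A}1)]
\item For each visited node $\nu$, its standing codes and the last two pin codes (or as many as exist) which it issued at stages in $H_t(\nu)$. They have the conditions with which they were issued.
\item For each visited node $\lambda$ with outcome $(s,\alpha)$, the $\alpha$-codes carried by $G_\lambda$ which were active at stage $s$. They now have condition $D_{\nu,\alpha}$, where $\nu$ is the node following $\lambda$ at stage $t$.
\end{enumerate}

\subsection{Questions}

We translate symbols into $\{R\}$-formulas by recursion along the tree, replacing $G_\lambda(X)$ by $\neg q[X]$ for the standing code $q$ with condition $\neg G_\lambda$. If $\lambda$ has level $m$, then $R_\lambda$ becomes a $\Pi_m$ formula and $G_\lambda$ becomes a $\Pi_{m+1}$ formula. Statements about $B_i$ are read through this translation. We convert them to arithmetical sentences as if $B_i$ were total.

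When a pin $\alpha$ with task $(i,\bar b)$ is created, it poses one question, about itself:
\begin{enumerate}
\item[(Q0)] There is $c\notin\bar b$ with $B_i\models q[\bar bc]$, where $q$ is the first pin code of $\alpha$.
\end{enumerate}
We arrange that a computation answering this question outputs its witness $c\notin\bar b$, and we then write $X_\alpha=\bar b\cup\{c\}$. For a trap, let $X_\alpha=\bar b$. Nodes other than pins pose no questions when they are created.

Suppose $\lambda$ has outcome $\infty$ at stage $s$. For each $\alpha$ which it watches, with task $(i,\bar b)$, the set $X_\alpha$ is defined at stage $s$. The question of $\lambda$ about $\alpha$ is the conjunction of the following.
\begin{enumerate}
\item[(Q1)] For no $\alpha$-code $q$ carried by $G_\lambda$ and active at $s$ does $q[X_\alpha]$ hold in $B_i$ with all its realizations inside $[0,s]$.
\item[(Q2)] If $\alpha=\lambda$ is a pin, then $B_i\models q[X_\alpha]$ for the pin code $q$ which $\lambda$ issued at $s$.
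\end{enumerate}
Statement (Q1) is a finite positive combination of statements $\neg G_\lambda(x,y,z)$. So all questions have the required complexity. This completes the construction.

\subsection{The true path}

\begin{lem}\label{truepath}
There is an infinite path of nodes, called \emph{true}, with the following properties. Each true node $\lambda$ has an infinite set $H(\lambda)$ of stages, containing all later true nodes, such that $H_t(\lambda)=H(\lambda)\cap[0,t]$ for $t\in H(\lambda)$. The guesses of $\lambda$ along $H(\lambda)$ have union $\emptyset^{(m)}$, where $m$ is its level. Moreover:
\begin{enumerate}[(a)]
\item If the true outcome of $\lambda$ is $\infty$, every question it poses along $H(\lambda)$ is true.
\item If it is $(s,\alpha)$, the question about $\alpha$ posed at $s$ is false, and all questions which $\lambda$ posed at earlier stages of $H(\lambda)$ are true.
\end{enumerate}
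\end{lem}
\begin{proof}
Let $H(0)=\omega$, and suppose $\lambda$ and $H(\lambda)$ are given. Along $H(\lambda)$ the sets $\sigma_t(\lambda)'$ increase to $\emptyset^{(m+1)}$, so a question is eventually answered if and only if it is true. If $\lambda$ has outcome $\infty$ only finitely often along $H(\lambda)$, then its outcome is eventually a constant wait. The stages with that outcome give the next node $\nu$ and the set $H(\nu)$.

Otherwise, all stages in $H(\lambda)$ with outcome $\infty$ lead to the same node $\nu$. Let $H(\nu)$ consist of those at which the guess of $\nu$ is an initial segment of $\emptyset^{(m+1)}$. These stages are never dropped from its history along $H(\lambda)$. Suppose there were only $n$ of them. Take a later $t\in H(\lambda)$ with outcome $\infty$ at which $\sigma_t(\lambda)'\res n$ is correct. Then $H_t(\nu)$ has at least $n+1$ elements, and the first $n+1$ have correct guesses, a contradiction. So $H(\nu)$ is infinite.

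In both cases $\nu\in H(\nu)\subseteq H(\lambda)$, and the remaining claims follow from Observation \ref{coherent}.
\end{proof}

\begin{lem}\label{lists}
For each $j$ there is a true node $\alpha_j$ with $\tau_{\alpha_j}=K\res j$ which is in position $j$ on the list of every true node from $\alpha_j$ on.
\end{lem}
\begin{proof}
A wait shortens the list, so the true path has infinitely many outcomes $\infty$. Hence $K_t$ increases to $K$ as $t$ runs through the true nodes following these outcomes. Suppose the lemma holds below $j$. Each sufficiently late such $t$ has a node $\alpha$ in position $j$ with $\tau_\alpha=K\res j$. This node can leave the list only through a wait $(s,\alpha)$. If it does, the $j$th task is retired. The next occupant of position $j$ then has no task, is not watched, and never leaves.
\end{proof}

Let $\hat\L$ be the union of the languages $\L_\nu$ for true $\nu$. A code which is active at infinitely many true nodes $t$ is active at almost all of them, with a fixed condition. These codes are the standing codes of true nodes, the last two pin codes of each true pin whose true outcome is a wait, and the codes given by (A2) for true waits. Together with their conditions they form a specification in $\hat\L$, which we call \emph{final}.

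Let $\hat T$ be the theory of the final specification, and let $T$ be its reduct to $\{R\}$.

\begin{lem}\label{reduct}
$\hat T$ is a definitional expansion of $T$, and the translation of $G_\lambda$ is correct for each true $\lambda$. Thus $T$ is strongly minimal, flat and non-disintegrated.
\end{lem}
\begin{proof}
Each symbol $U\neq R$ of $\hat\L$ is owned by a true node $\nu$, and $U$ or $\neg U$ is the condition of a final code carried by $R_\nu$. Apply Corollary \ref{coding} inductively along the true path, and then Theorem \ref{sm}.
\end{proof}

\section{Building the recursive models of $T$}

Fix $e$. In this section we build a recursive model of $T$ of dimension $d_e$.

Call an outcome \emph{bad} if it is a wait $(s,\alpha)$ for a pin $\alpha$ of rank less than $e$, or the outcome $\infty$ of a trap of rank less than $e$. By the rules for retiring tasks, the true path has only finitely many bad outcomes. Fix a true node $\nu^*$ beyond all of them. A stage, or node, is \emph{good} if its path passes through $\nu^*$ and has no bad outcome from there on. The set of good stages is recursive, and we act only at these stages.

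Points, once added, are permanent. Edges may be withdrawn and restored, according to the following rule. For $U=R$, and for each symbol $U$ owned by a node visited at stage $t$, we define a set of stages $I_t(U)$.
\begin{itemize}
\item $I_t(R)=[0,t]$.
\item If $U$ is $P_\nu$ or a spare symbol of $\nu$, then $I_t(U)=H_t(\nu)$.
\item $I_t(G_t)=\emptyset$. If $\nu$ follows $\lambda$ at stage $t$, then $I_t(G_\lambda)$ is $H_t(\nu)$ when the outcome is $\infty$, and $I_s(G_\lambda)\cup H_t(\nu)$ when the outcome is $(s,\alpha)$.
\end{itemize}
For good $t$, the structure $M_t$ has all the points added so far, and its $U$-edges are those created at stages in $I_t(U)$. We call a structure \emph{$t$-legal} if it obeys the bounds for $\L_t$-patterns given by the codes active at $t$. Conditions are evaluated using all edges, including the $P_\lambda$-edges for which $P_\lambda\notin\L_t$.

\subsection*{Construction:}

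Fix a recursive enumeration $(\gamma_h,f_h)$ of the sites with base in $\omega$, in all of our symbols, in which each occurs infinitely often. New points are always the least unused numbers. At a good stage $t$ we take three steps.
\begin{enumerate}
\item Suppose $t$ immediately follows a wait of $\lambda$. Consider each ordinary edge (see step 3) created so far whose symbol is owned by a node beyond the outcome $\infty$ of $\lambda$. Create a \emph{copy} of it: an edge on the same set, with an unused spare symbol of $t$.
\item Add $t+1$ new points, and let $Z_t$ be the set of all points so far. Create \emph{block edges} on the whole set $Z_t$, each with an unused spare symbol of $t$, until $\delta_{\L_t}(Z_t)=g(e,\tau_t)$. Call the current structure $M_t^-$.
\item Let $h$ be the length of the path to $t$. Suppose $\gamma_h$ is an $\L_t$-pattern with at most $t$ points, $f_h$ maps into $Z_t$, and $M_t^-\oplus_{f_h}\gamma_h$ is $t$-legal. Then make this extension, call its new edges \emph{ordinary}, and let $C_t$ be the set of its new points. Otherwise let $C_t=\emptyset$.
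\end{enumerate}

By induction $|M_t|\leq\ell(t)$. There are no more ordinary edges than points, so we have enough spare symbols. The count in Lemma \ref{delta}(b) shows that $\delta_{\L_t}\geq0$ after step 1. Since $g(e,\tau_t)\leq|\tau_t|\leq t$, step 2 is therefore possible.

\subsection*{Verification:}

\begin{lem}\label{records}
Let $\nu$ be visited at stage $t$.
\begin{enumerate}[(a)]
\item If $u\in I_t(U)$, then $I_u(U)=I_t(U)\cap[0,u]$.
\item $H_t(\nu)\subseteq I_t(U)$ for $U\in\L_\nu\cup\{P_\nu\}$, and $I_t(R_\nu)\cap[\nu,t]=H_t(\nu)$.
\item If $u\in H_t(\nu)$, then $I_t(G_\nu)\cap[0,u]\subseteq I_u(G_\nu)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows from Observation \ref{coherent}. The first half of (b) holds because histories shrink along the path. For the second half, $I_t(R_\nu)$ is the history of the first node on the path with the same level as $\nu$. All outcomes from that node to $\nu$ are waits, and each passes to a final segment.

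For (c), let $u<v$ be consecutive in $H_t(\nu)$. Let $s\leq u$ be the last stage of $H_u(\nu)$ at which $\nu$ was created or had outcome $\infty$. Then $I_s(G_\nu)\subseteq I_u(G_\nu)$. If $v$ continues the wait taken at $u$, then $I_v(G_\nu)=I_u(G_\nu)\cup\{v\}$. Otherwise $I_v(G_\nu)\subseteq I_s(G_\nu)\cup\{v\}$. Now use induction along $H_t(\nu)$.
\end{proof}

\begin{obs}\label{once}
Each ordinary edge is represented at most once in $M_t$, either by itself or by a copy.
\end{obs}
\begin{proof}
$R$-edges are not copied. For any other ordinary edge, let $\eta$ own its symbol. The edge itself can be in $M_t$ only if $\eta$ is visited at $t$. A copy can be in $M_t$ only if the paths to $\eta$ and to $t$ diverge, and the copy was made by the first node after the divergence on the path to $t$.
\end{proof}

\begin{lem}\label{delta}
Let $t$ be good, and let $\eta$ be a good node on the path to $t$.
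\begin{enumerate}[(a)]
\item $M_\eta$ is an induced substructure of $M_t$.
\item $\delta_{\L_\eta}(Y)\geq0$ for all $Y\subseteq M_t$. If $\nu$ is the last good node on the path to $\eta$ with $Z_\nu\subseteq Y$, then $\delta_{\L_\eta}(Y)\geq g(e,\tau_\nu)$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{records}(a,b), $M_\eta$ and $M_t$ have the same edges among those created by stage $\eta$. (For a symbol $P_\lambda\notin\L_\eta$ with $\lambda$ before $\eta$, use $\eta\in H_t(\lambda)$.) Any other edge of $M_t$ is a later block edge, a later ordinary edge, or a copy of an ordinary edge whose symbol is owned by a node beyond $\eta$. In each case it contains a point outside $M_\eta$. This gives (a).

For each $u$, at most $|Y\cap C_u|$ of the ordinary edges created at stage $u$ lie in $Y$. So by Observation \ref{once}, $\delta_{\L_\eta}(Y)\geq0$ if $Y$ contains no block edge in the language $\L_\eta$. If $\nu$ is as in the statement, the same count shows that at most $|Y\setminus Z_\nu|$ of the $\L_\eta$-edges in $Y$ are not inside $Z_\nu$. By (a), $\delta_{\L_\eta}(Z_\nu)=g(e,\tau_\nu)$.
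\end{proof}

The next lemma is the heart of the verification. It says that a condition to which we have committed remains true for as long as the edges recording the commitment are present.

\begin{lem}\label{persist}
Let $u<t$ be good. Let $q$ be a code with at most $\ell(u)$ points which is active at $t$ and is carried by a symbol $G$ with $u\in I_t(G)$. Then $q$ is active at $u$. If $X$ satisfies the stage $u$ condition of $q$ in $M_u$, then it satisfies the stage $t$ condition of $q$ in $M_t^-$.
\end{lem}
\begin{proof}
By its size, $q$ was issued before stage $u$.

Suppose first that $q$ is active at $t$ by (A1), and was issued by $\nu$. By Lemma \ref{records}(b), $u\in H_t(\nu)$. So $q$ is active at $u$ with the same condition. The edges of $M_u$ with symbols in $\L_\nu\cup\{P_\nu\}$ are edges of $M_t^-$, and this handles every condition except $\neg G_\nu(X)$. A $G_\nu$-edge of $M_t^-$ inside $M_u$ was created by stage $u$, so it is an edge of $M_u$ by Lemma \ref{records}(c). This handles $\neg G_\nu(X)$.

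Now suppose that $q$ is active by (A2). Then $G=G_\lambda$, the outcome of $\lambda$ at $t$ is a wait $(s,\alpha)$ leading to a node $\nu$, and the condition is $D_{\nu,\alpha}$. If $u\in H_t(\nu)$, we argue as before. Otherwise $u\in I_s(G_\lambda)$. The code $q$ was issued by a node $\eta$ visited at $s$ with $R_\eta=G_\lambda$. By Lemma \ref{records}(b), $u\in H_s(\eta)$, so $q$ is active at $u$ with its original condition.

The paths at $u$ and $t$ diverge at $\lambda$, and both pass through $\nu^*$. So $\nu$ and $\eta$ are good, and neither of the two outcomes of $\lambda$ is bad. By Lemma \ref{delta}(a), it suffices to show that $D_{\nu,\alpha}(X)$ holds in $M_\nu^-$. Note that $X\subseteq Z_\nu$ and $\delta_{\L_\nu}(Z_\nu)=g(e,\tau_\alpha)$. The rank of $\alpha$ is at least $e$, and $\tau_\alpha$ permits its task.

If $\alpha$ is a trap, then $g(e,\tau_\alpha)<|X|$, and $Z_\nu$ is a witness. So let $\alpha$ be a pin, and write $|X|=k+1$. Then $g(e,\tau_\alpha)\neq k$. If $g(e,\tau_\alpha)<k$, then $Z_\nu$ witnesses the second alternative in $D_{\nu,\alpha}$.

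It remains to consider $g(e,\tau_\alpha)>k$. Since $P_\alpha\notin\L_\eta$ and $D_{\eta,\alpha}(X)$ holds in $M_u$, there is $Y\supseteq X$ in $M_u$ with $\delta_{\L_\eta}(Y)\leq k$. As $\eta$ issued an $\alpha$-code, every node $\eta'$ after $\lambda$ on the path to $\eta$ has $\tau_{\eta'}\succeq\tau_\alpha$, and hence $g(e,\tau_{\eta'})>k$. By Lemma \ref{delta}(b), $Y$ contains none of these sets $Z_{\eta'}$. So each $\L_\eta$-edge of $M_u$ in $Y$ is of one of two kinds.
\begin{itemize}
\item Its symbol is in $\L_\lambda\cup\{G_\lambda\}$. Then it is an edge of $M_\nu^-$, by Lemma \ref{records}(a,b) and the definition of $I_\nu(G_\lambda)$.
\item It represents an ordinary edge whose symbol is owned by a node beyond the outcome $\infty$ of $\lambda$. Then that edge was copied at stage $\nu$.
\end{itemize}
By Observation \ref{once}, distinct edges of $Y$ give distinct edges of $M_\nu^-$. None of these has symbol $P_\alpha$. Thus $\delta_{\L_\nu\setminus\{P_\alpha\}}(Y)\leq k$ in $M_\nu^-$, as required.
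\end{proof}

\begin{lem}\label{legal}
For each good $t$, both $M_t^-$ and $M_t$ are $t$-legal.
\end{lem}
\begin{proof}
We use induction on $t$. By step 3, it suffices to consider $M_t^-$. Suppose an $\L_t$-pattern $\gamma$ has $r\geq|X|+3$ disjoint realizations at a site with base $X$. Let $W$ be the union of $X$ and these realizations, and let $u$ be the stage at which the last point of $W$ was added.

That point was not added in step 2. If it had been, then $W\subseteq Z_u$, and the only edges inside $Z_u$ through that point would be block edges on all of $Z_u$. But each point of $W$ is on an edge of one realization, and this edge omits the other realizations.

So $u<t$, and $W$ is a subset of $Z_u\cup C_u$ which meets $C_u$. By Observation \ref{once}, $Z_u\leq Z_u\cup C_u$ in $M_t^-$. By Lemma \ref{count}(b), some realization lies in $C_u$. Thus for each symbol $U$ of $\gamma$, the structure $M_t^-$ has a $U$-edge inside $Z_u\cup C_u$ which meets $C_u$. If this edge were a copy, $U$ would be a spare symbol of a node created after $u$, and this would be the only $U$-edge inside $Z_u\cup C_u$. This is impossible, since $r>1$. So the edge is ordinary, and therefore $U\in\L_u$ and $u\in I_t(U)$.

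By Lemma \ref{records}(a), all $r$ realizations are present in $M_u$. Since $M_u$ is $u$-legal, $r=|X|+3$. If $\gamma$ is a code active at $t$, then it is active at $u$ by Lemma \ref{persist}. So $X$ satisfies its condition in $M_u$, and by the same lemma $X$ satisfies its condition in $M_t^-$.
\end{proof}

Let $N$ be the $\hat\L$-reduct of the union of the chain $(M_t)$, where $t$ ranges over the true nodes from $\nu^*$ on. Its $R$-edges are all the $R$-edges ever created, and each is created at the same stage as its largest point. So its reduct to $\{R\}$ is recursive.

\begin{lem}
$N$ is a model of $\hat T$ of dimension $d_e$.
\end{lem}
\begin{proof}
In this proof $t$ ranges over large true nodes. Lemma \ref{delta}(b) gives (T1). Each final code is active at $t$ with its final condition, and conditions are existential. So Lemma \ref{legal} gives (T2).

For (T3), fix a site $(\gamma,f)$ in $N$. It is considered in step 3 for infinitely many $t$, and by (T2) it is extended only finitely often. So $E_t=M_t^-\oplus_f\gamma$ fails to be $t$-legal for infinitely many $t$. We regard the structures $E_t$ as a chain whose union has $\hat\L$-reduct $E=N\oplus_f\gamma$. By the proof of Lemma \ref{violation}, a single site $(\gamma',f')$, with base $X'$, is responsible infinitely often. If it has $|X'|+4$ disjoint realizations in $E$, we are done. Otherwise it has $|X'|+3$, the pattern $\gamma'$ is a final code, and its condition fails on $X'$ in infinitely many $E_t$. Then the condition fails in $E$, so again $E$ is not legal.

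By Theorem \ref{sm} and Lemma \ref{delta},
\[
\min\{g(e,\tau_\nu)\mid\nu\geq t\text{ true}\}\leq\dim(Z_t)\leq g(e,\tau_t).
\]
So $\dim(N)=\liminf_tg(e,\tau_t)$. By Lemma \ref{lists}, for each $j$ almost all $\tau_t$ extend $K\res j$, and infinitely many $\tau_t$ are initial segments of $K$. Hence this limit inferior is $d_e$.
\end{proof}

\begin{cory}\label{positive}
$S\subseteq\SRM(T)$.
\end{cory}

\section{Defeating other models}

Suppose that $B=B_i$ is total and is a model of $T$. We expand it to a model of $\hat T$. By Lemma \ref{reduct}, the questions which true nodes pose about $B$ have their intended meaning. Throughout this section, $\alpha$ is a true pin or trap with a task $(i,\bar b)$, and $X_\alpha$ has the value which it takes along $H(\alpha)$.

\begin{lem}\label{watch}
Suppose a true node $\lambda$ watches $\alpha$ and has true outcome $\infty$. If $q$ is an $\alpha$-code issued by a true node $\eta$ with $R_\eta=G_\lambda$, then $B\models\neg q[X_\alpha]$.
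\end{lem}
\begin{proof}
Otherwise, choose a true node $s\geq\eta$ so large that $[0,s]$ contains realizations witnessing $q[X_\alpha]$. At stage $s$ the code $q$ is active and $\lambda$ has outcome $\infty$. So $\lambda$ poses a question whose part (Q1) is false, contradicting Lemma \ref{truepath}(a).
\end{proof}

\begin{lem}\label{wait}
If a true node $\lambda$ has true outcome $(s,\alpha)$, then $\bar b$ is dependent in $B$.
\end{lem}
\begin{proof}
Let $\nu$ be the true node following $\lambda$. The question about $\alpha$ which $\lambda$ posed at $s$ is false. Each code mentioned in its part (Q1) has final condition $D_{\nu,\alpha}$. So if (Q1) is false, then $B\models D_{\nu,\alpha}(X_\alpha)$ by Corollary \ref{coding}.

Suppose $\alpha\neq\lambda$. Then $\alpha$ is a pin and the question is just (Q1). Hence $X_\alpha$ satisfies the $\alpha$-code issued by $\nu$. This code is carried by $G_{\lambda'}$, where $\lambda'$ is the last node before $\nu$ with true outcome $\infty$. Since $\alpha$ is on the list of $\lambda$, its true outcome is $\infty$. So $\lambda'$ is $\alpha$ or lies between $\alpha$ and $\lambda$, and therefore watches $\alpha$. This contradicts Lemma \ref{watch}.

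Thus $\alpha=\lambda$. If it is a trap, then $B\models D_{\nu,\alpha}(\bar b)$, so $\bar b$ is dependent.

If it is a pin, then $P_\alpha\in\hat\L$, and its last two pin codes (or its only one, if $s=\alpha$) define $P_\alpha$. By Lemma \ref{unblock}, $\bar b$ extends to a $P_\alpha$-edge. So the false question is not (Q0), and $s\neq\alpha$. The previous question of $\alpha$ about itself was true, so $X_\alpha$ satisfies the older of the two pin codes. Hence $B\models P_\alpha(X_\alpha)$, which makes (Q2) true. So (Q1) is false, and there is a witness $Y$ for $D_{\nu,\alpha}(X_\alpha)$. Counting the edge $P_\alpha(X_\alpha)$, either alternative gives $\delta(Y)<|X_\alpha|-1=|\bar b|$. So $\bar b$ is dependent.
\end{proof}

\begin{lem}\label{negative}
$\dim(B)\in S$.
\end{lem}
\begin{proof}
Suppose $B$ has a finite basis $\bar b$ with $|\bar b|\notin S$. For large $j$, the string $K\res j$ permits the pin task $(i,\bar b)$. By Lemma \ref{wait}, this task is never retired on the true path. So it is assigned to one of the nodes $\alpha=\alpha_j$ of Lemma \ref{lists}. Every later true node $\eta$ has $\alpha$ on its list and issues an $\alpha$-code. By Lemma \ref{watch}, $B\models\neg D_{\eta,\alpha}(X_\alpha)$ for all such $\eta$. The languages $\L_\eta$ exhaust $\hat\L$, so no finite $Y\supseteq X_\alpha$ has $\delta(Y)<|X_\alpha|$. Thus $X_\alpha$ is an independent set properly containing a basis, a contradiction.

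Suppose $\dim(B)=\omega\notin S$. Then each $d_e$ is finite, and we choose an independent $\bar b$ with $|\bar b|>d_e$ for all $e\leq i$. Every $K\res j$ permits the trap task $(i,\bar b)$. No true trap $\alpha$ of rank $i$ has true outcome $\infty$, since the next true node would issue an $\alpha$-code with condition ``true'', contrary to Lemma \ref{watch}. Together with Lemma \ref{wait}, this shows that our task is never retired on the true path. So it is assigned to some $\alpha_j$, whose true outcome must be a wait. But any wait at $\alpha_j$ removes $\alpha_j$ from the list, contradicting Lemma \ref{lists}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (3). If $S\neq\emptyset$, then (1) follows from Lemma \ref{reduct}, Corollary \ref{positive} and Lemma \ref{negative}. For $S=\emptyset$, work in the language $\{R\}$ and assign the condition $R(X)$ to an arbitrary set of codes of arity $3$. By Corollary \ref{coding} this gives continuum many theories as in Theorem \ref{sm}, and one of them has no recursive model. Clearly (1) implies (2).

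To see that (2) implies (3), we refine the count in \cite{Ni99}. Let $T$ be uncountably categorical with a recursive model, so that $T\leq_T\emptyset^{(\omega)}$. By \cite{BL}, there are formulas $\theta(\bar y)$ and $\psi(x,\bar y)$ and a number $p$ such that $\theta$ isolates a type and, whenever $M_k\models\theta(\bar a)$, the set $\psi(M_k,\bar a)$ is strongly minimal and has dimension $p+k$ over $\bar a$. Being an index of a recursive model of $T$ is $\Pi^0_1$ in $\emptyset^{(\omega)}$, and so is independence over $\bar a$ in such a model. Thus $\emptyset^{(\omega+1)}$ can list the recursive models $N_e$ of $T$, find a realization $\bar a_e$ of $\theta$ in each, and compute
\[
f(e,s)=\max\bigl\{0,\ \dim\bigl(\psi(N_e,\bar a_e)\cap[0,s]\,/\,\bar a_e\bigr)-p\bigr\}.
\]
Then $\SRM(T)=\{\sup_sf(e,s)\mid e\in\omega\}$.
\end{proof}

\section{Model complete theories}

We finish with Theorem \ref{mc}. Andrews and Mermelstein reduced the problem to finding infinite r.e.\ subsets of submodels, which they obtained from flatness. We obtain them from a theorem of Pillay, which rests on Hrushovski's work on unimodularity \cite{Hr92}. As usual, we take signatures to be relational.

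\begin{fact}[{\cite[Section 3]{AM2}}]\label{down}
Let $N$ be a finite-dimensional recursive model of a model complete strongly minimal theory. If an elementary submodel $M$ of $N$ contains an infinite r.e.\ set, then $M$ has a recursive copy.
\end{fact}

\begin{fact}[{\cite[Corollary 1.2]{Pi}}]\label{pf}
If every sentence of a strongly minimal theory has a finite model, then the theory is locally modular.
\end{fact}

Call $\theta(\bar x,y)$ \emph{algebraic} if $T$ proves a finite bound, independent of $\bar x$, on the number of its solutions $y$.

\begin{lem}\label{generate}
Let $T$ be strongly minimal and not locally modular, and let $M\models T$. Then some finite subset of $M$ has infinite closure under some finite set of algebraic formulas.
\end{lem}
\begin{proof}
Suppose not, and let $\psi\in T$ be written using $\neg$, $\wedge$ and $\exists$. By strong minimality there is $n$ such that, for each subformula $\exists y\,\theta(\bar x,y)$ of $\psi$ and each $\bar a$, either $\theta(\bar a,M)$ or its complement has fewer than $n$ elements. The formulas $\theta(\bar x,y)\wedge\exists^{<n}z\,\theta(\bar x,z)$ are algebraic. Let $A\subseteq M$ be a finite set with at least $n$ elements which is closed under them. For $\bar a$ in $A$, each non-empty set $\theta(\bar a,M)$ meets $A$. By induction, $A$ and $M$ agree on all subformulas of $\psi$, so $A\models\psi$. This contradicts Fact \ref{pf}.
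\end{proof}

\begin{proof}[Proof of Theorem \ref{mc}]
Let $T$ be model complete, strongly minimal and not locally modular. Let $k<m<\omega$, let $N$ be a recursive copy of $M_m$, and let $M\prec N$ be isomorphic to $M_k$. By model completeness, each of the finitely many formulas in Lemma \ref{generate} defines an r.e.\ relation on $N$. So $M$ contains an infinite r.e.\ set, and $k\in\SRM(T)$ by Fact \ref{down}.

Conversely, each set which meets $\omega$ in an initial segment is the spectrum of a model complete, flat, non-disintegrated strongly minimal theory, by \cite{A0n,AM1}; see \cite[Theorem 1]{AM2}. Such a theory is not locally modular: a locally modular non-disintegrated theory interprets an infinite group, and a flat theory does not \cite{Hr93}.
\end{proof}

\end{document}
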